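\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,geometry}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{imported}{Imported Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pow}{pow}
\DeclareMathOperator{\rt}{root}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\sk}{sk}

\title{Polynomial Space for $(1+\eps)$-Approximate\\ $\ell_p$ Nearest Neighbor Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
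We study nearest neighbor search in $\ell_p$ for a fixed $p>2$. A set $P$ of
$n$ points in $\R^d$ must be preprocessed so that, given a query $q$, we can
quickly find $\hat x\in P$ with
\[
  \|q-\hat x\|_p\le(1+\eps)\min_{x\in P}\|q-x\|_p .
\]
We achieve this with space $n^{O(\eps^{-p})}\poly(d)$ and query time
$d\cdot\poly(1/\eps,\log nd)$. Guarantees of this kind have been known for
$p\le2$ since 1998. To our knowledge, all earlier structures for $p>2$ with
polynomial space and sublinear query time lose at least a large constant
factor. A cell-probe lower bound shows that the exponent $\eps^{-p}$ is
necessary for structures making constantly many probes; ours makes
$O(\log\log d)$ lookups per search radius.

Two constructions underlie our results. The first is an $O(\eps^{-p})$-bit
sketch for distances in the $\ell_p$ ball, obtained by rounding the $p$th power
of a vector and decoding with the $p$th root. The second composes such
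roundings across a hierarchy of scales. With it, we prove that storing all
distances among $n$ points of $\ell_p$ with aspect ratio $\Phi$, up to a factor
$1\pm\eps$, takes $\Theta(\eps^{-p}n\log n+n\log\log\Phi)$ bits.
\end{abstract}

\section{Introduction}

We consider the problem of preprocessing $n$ points $P\subset\R^d$ so that an
approximately closest point to a query can be found without scanning $P$. It is
a basic primitive in retrieval, classification and clustering, and its
difficulty depends strongly on the norm. The $\ell_p$ norms with $2<p<\infty$
give extra weight to large coordinate differences without being determined by a
single one. Two questions guide this paper:
\begin{enumerate}
\item Can a data structure of polynomial size answer $\ell_p$ queries to
accuracy $1+\eps$, in time polynomial in $d$ and $\log n$?
\item How many bits are needed just to remember the distances within $P$ to
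that accuracy?
\end{enumerate}

Both are well understood for $p\in\{1,2\}$. Indyk and Motwani (see \cite{HIM})
and Kushilevitz, Ostrovsky and Rabani \cite{KOR} answered the first with space
$n^{O(\eps^{-2})}\poly(d)$. Andoni, Indyk and P\u{a}tra\c{s}cu \cite{AIP} showed
that this exponent is necessary with constantly many probes. Indyk and Wagner
\cite{IW} answered the second: if all distances lie in $[1,\Phi]$, then
$\Theta(\eps^{-2}n\log n+n\log\log\Phi)$ bits are necessary and sufficient.

These results rest on short sketches or embeddings that do not depend on the
data. For $p>2$, such sketches need $\Omega(d^{1-2/p})$ bits even for a constant
approximation \cite{BJKS}. A long line of work has developed other methods
\cite{And,BG,ANNRW,KNT,BBM,KPS}, but the approximation factors it reaches are
bounded away from~$1$.

\subsection{Our Contributions}

We answer both questions for every fixed $p>2$. Implied constants depend only on
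$p$, and $\eps\in(0,\frac12]$ throughout.

\begin{theorem}\label{thm:main}
For every set $P\subset\R^d$ of $n$ points there is a randomized data structure
with space and preprocessing time $n^{O(\eps^{-p})}\poly(d)$ such that, for each
$q\in\R^d$, it returns with probability at least $0.9$ a point $\hat x\in P$ with
$\|q-\hat x\|_p\le(1+\eps)\min_{x\in P}\|q-x\|_p$. The query time is
$d\,\eps^{-2p}\polylog(nd/\eps)$.
\end{theorem}

A binary search reduces the task to a single search radius, which we scale
to~$1$. Algorithm~\ref{alg:const} then finds a data point $a$ within a constant
distance $R$ of the query. Algorithm~\ref{alg:eps} sketches the residual $q-a$
and reads the answer from a table. The tables and constants are defined in
Section~\ref{sec:nn}. Both algorithms output $\bot$ if a step returns $\bot$.

\begin{algorithm}[h]
\caption{Near neighbor query, constant factor approximation (after \cite{BG})}
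\label{alg:const}
\begin{algorithmic}[1]
\State Look up $q$ in the Euclidean table of $P$ to get $a\in P$
\For{$k=0,\dots,K-1$}
\State Look up the signed power $(q-a)^{p/2}$ in table $(a,k)$, and replace $a$
by the result
\EndFor
\State Return $a$ if $\|q-a\|_p\le R$, and $\bot$ otherwise
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[h]
\caption{Near neighbor query, relative error approximation}
\label{alg:eps}
\begin{algorithmic}[1]
\State Run Algorithm~\ref{alg:const} to get $a$
\State Compute the string $\sk((q-a)/(4R))$, and return $\bot$ if it has more
than $\Lambda$ bits
\State Look up this string in the sketch table of $a$ to get $x\in P$
\State Return $x$ if $\|q-x\|_p\le1+\eps$, and $\bot$ otherwise
\end{algorithmic}
\end{algorithm}

Space can be traded for time. In particular, sublinear query time is possible
with subquadratic space for every fixed $\eps$.

\begin{corollary}\label{cor:trade}
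For every $\beta\in(0,1]$, the same accuracy is achievable with space and
preprocessing time $n^{1+\beta}\poly(d)$ and query time
$n^{1-\Omega(\beta\eps^p)}\,d\,\eps^{-2p}\polylog(nd/\eps)$.
\end{corollary}

The exponent in Theorem~\ref{thm:main} has a matching lower bound for few
probes. Let $\eps_0=1/(25p)$.

\begin{theorem}\label{thm:lb}
Let $n$ be sufficiently large and $n^{-1/(2p)}\le\eps\le\eps_0$. There are
$d=O(\eps^{-4p}\log^2n)$ and $r\ge1$ with the following property. Suppose a
cell-probe structure for sets of at most $n$ points in $\ell_p^d$ distinguishes,
with probability $\frac23$, queries within distance $r$ of the set from queries
at distance more than $(1+\eps)r$. If it probes $Q$ cells of $w$ bits, where
$Qw\le n^{1/3}$, then it has $n^{\Omega(\eps^{-p}/Q)}$ cells.
\end{theorem}

For the second question, a \emph{compression} of a point set is a bit string
from which a fixed decoder, given only $n,p,\eps,\Phi$, recovers every pairwise
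distance up to a factor $1\pm\eps$.

\begin{theorem}\label{thm:comp}
Let $\Phi\ge8$. Every set of $n$ points in $\ell_p^d$ with all distances in
$[1,\Phi]$ has a compression of
\[
  O(\eps^{-p}n\log n+n\log\log\Phi)
\]
bits, regardless of $d$. For $n^{-1/(2p)}\le\eps\le\eps_0$, this is optimal up to
a constant factor.
\end{theorem}

We do not optimize the dependence on $p$, and we claim nothing for $p=\infty$.
As in the Euclidean case, Theorem~\ref{thm:lb} does not exclude smaller
structures that make $\polylog n$ probes.

\subsection{Our Approach and Comparison to Existing Techniques}

A similar rounding appears in the work of Meyer, Musco, Musco, Woodruff and Zhou
\cite{MMMWZ} on polynomial regression. Raising a vector to a power moves it from
$\ell_p$ to a norm with exponent at most $2$. Used directly, this gave only
constant factor regression. They reached $1+\eps$ by \emph{rounding} the powered
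vector and taking roots, which yields an equally small rounding of the original
vector with controlled error in every coordinate.

Nearest neighbor search has the same obstacle. Bartal and Gottlieb \cite{BG}
recenter at a nearby data point and apply the power $p/2$, the Mazur map, to
move into $\ell_2$. This map distorts distances, and their approximation factor
is $2^{O(p)}$. Krauthgamer, Petruschka and Sapir \cite{KPS} improve the factor by
recursion. Other approaches go through $\ell_\infty$ \cite{And}, nonlinear
spectral gaps \cite{ANNRW}, or average distortion \cite{KNT,BBM}. We keep the
localization of \cite{BG}, but in the last step we transport a rounding through
the power map, a step resembling that in \cite{MMMWZ}. Distances are then estimated in the original
norm. Table~\ref{tab} compares the results known to us.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}\hline
Approach & Approximation & Space & Query time\\\hline\hline
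Reduction to $\ell_\infty$ \cite{And} & $O(\log\log d)$ & $n^{O(1)}$ & sublinear\\
Mazur map \cite{BG} & $2^{O(p)}$ & $n^{O(1)}$ & $\polylog n$\\
Recursive Mazur map \cite{KPS} & $p^{O(1)+\log\log p}$ & $n^{O(1)}$ & $\polylog n$\\
Average distortion embedding \cite{KNT} & $O(p/\rho)$ & $n^{1+\rho}$ & $n^\rho$\\
Average distortion sketch \cite{BBM} & large constant & $n^{O(1)}$ & sublinear\\\hline
\textbf{Theorem~\ref{thm:main}} & $1+\eps$ & $n^{O(\eps^{-p})}$ & $\polylog n$\\\hline
\end{tabular}
\caption{Nearest neighbor search in $\ell_p$ for fixed $p>2$. Factors polynomial
in $d$ and $1/\eps$ are omitted.}
\label{tab}
\end{table}

For compression with $p>2$, the bound of \cite{IW} grows like $nd$. A recent
preprint \cite{OAI} embeds $n$ points of $L_p$ into $\ell_p^{n^{o(1)}}$ with any
fixed distortion above $1$. Combining the two gives $n^{1+o(1)}$ bits for fixed
$\eps$ and polynomial $\Phi$, where Theorem~\ref{thm:comp} gives $O(n\log n)$.
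That embedding is defined only on the given points, so it does not handle
queries.

We borrow several other tools. Dividing coordinates by uniform random variables
is precision sampling \cite{AKO}. Recentering, rescaling coordinates at random
and keeping the large ones is also the basis of the constant factor sketch in
\cite{BBM}. Our estimator is a multilevel Monte Carlo scheme \cite{Gil}, and our
hierarchy is a variant of the Thorup--Zwick emulator \cite{TZ}. The lower bounds
adapt the Euclidean instances of \cite{AIP,IW}.

\section{Technical Overview}

This section is informal. Complete proofs follow.

\subsection{Rounding Through the Power Map}

If $y$ lies in the unit ball of $\ell_p$, its signed $p$th power lies in the unit
ball of $\ell_1$. Let $G$ multiply coordinate $i$ by $(\mu/U_i)^{1/p}$, where the
$U_i$ are uniform in $(0,1]$. Round the signed $p$th power of $Gy/\theta$ toward
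zero. By the $\ell_1$ bound, at most $\mu/\theta^p$ of the resulting integers are
nonzero in expectation, whatever the dimension. Taking roots recovers every
coordinate of $Gy$ to within $\theta$.

When $\mu/\theta^p$ is small, usually at most one coordinate survives in $Gx$ and
$Gy$ together. We therefore store its value and omit its index. The two stored
values approximate $\|G(x-y)\|_\infty$, which exceeds a constant with probability
roughly proportional to $\mu\|x-y\|_p^p$. Counting these events estimates the
distance.

\subsection{Reaching the Exponent $\eps^{-p}$}

Error $\eps$ requires about $\eps^{-2}$ events and precision $\theta\approx\eps$,
which would cost $\eps^{-p-2}$ stored values. Instead we estimate the difference
between consecutive precisions. At precision $\theta$ this difference has size
$O(\theta)$, so about $(\theta/\eps)^2$ events suffice, at cost
$\eps^{-2}\theta^{2-p}$. For $p>2$ these costs form a geometric series with sum
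$O(\eps^{-p})$. To keep a logarithm from entering, we tolerate frequent
collisions at the finest precisions and limit their effect by clipping.

\subsection{Beyond the Unit Ball}

The sketch has additive error, so it needs a nearby origin. For search,
polynomial space lets us build one table for each possible origin. For
compression we can afford only $O(n)$ difference vectors. We express each
$x_u-x_v$ as a sum of stored vectors, where those at level $j$ may be $3^j$ times
longer than $x_u-x_v$. These need finer rounding and some index information, but
they are exponentially rare. The decoder adds them from the top level down,
discarding cancelled coordinates before it shortens the indices.

\paragraph{Organization of the rest of the paper.}
Section~\ref{sec:sketch} constructs the sketch. Section~\ref{sec:nn} proves
Theorem~\ref{thm:main} and Corollary~\ref{cor:trade}, Section~\ref{sec:comp}
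gives the compression scheme, and Section~\ref{sec:lb} proves the lower bounds.
Three standard arguments are deferred to the appendix.

\section{Preliminaries}

We write $\|\cdot\|$ for the $\ell_p$ norm and $y(i)$ for the $i$th coordinate of
$y$. The letter $C$ denotes constants depending only on $p$, and we assume
$n,d\ge4$. Algorithms run on a real RAM that can take powers and floors and
sample uniform and Gaussian variables. Tables indexed by strings are stored as
tries.

For $\theta>0$, $a\in\R$ and $k\in\mathbb Z$, define
\[
  \pow_\theta(a)=\sgn(a)\lfloor|a/\theta|^p\rfloor,\qquad
  \rt_\theta(k)=\theta\sgn(k)|k|^{1/p}.
\]
Since $|s^{1/p}-t^{1/p}|\le|s-t|^{1/p}$ for $s,t\ge0$, we have
\begin{equation}\label{eq:round}
  |\rt_\theta(\pow_\theta(a))-a|\le\theta,\qquad
  \pow_\theta(a)=0\iff|a|<\theta .
\end{equation}
Let $\phi(\alpha)=\alpha\ln(e+1/\alpha)$. The next two lemmas are proved in the
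appendix.

\begin{lemma}[Sparse lists]\label{lem:list}
Nonzero integer lists of a known length $M$ have an efficiently computable
prefix-free code with the following property. If a random list satisfies
$\Pr[|N_k|\ge h]\le\alpha/h$ for all $k\in[M]$ and all integers $h\ge1$, then its
expected code length is $O(M\phi(\alpha))$, where the zero list counts as length
$0$.
\end{lemma}

\begin{lemma}[Euclidean tables, after \cite{KOR}]\label{lem:euclid}
Given at most $n$ points in $\R^d$, a radius $s>0$ and $\delta\in(0,\frac12]$, one
can build a random table in time $d\poly(n/\delta)$. A query $y$ makes one lookup
and takes time $O(d\log(n/\delta))$. If some point is within Euclidean distance
$s$ of $y$, then with probability at least $1-\delta$ the table returns a point
within Euclidean distance $4s$.
\end{lemma}

\section{Sketching the $\ell_p$ Ball}\label{sec:sketch}

\subsection{Blocks and Collisions}

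Fix an integer $T\ge1$. For $0\le t\le T$ and $j\ge0$, put
\[
  \theta_{t,j}=\frac{2^{-t}5^{-j}}{60},\qquad \mu=\theta_{T,0}^p,\qquad
  \alpha_t=\frac{\mu}{\theta_{t,0}^p}=2^{-p(T-t)},\qquad
  B=\lceil2\cdot15^{2p}\rceil .
\]
A \emph{block} assigns to each coordinate $i\in[d]$ a uniform $U_i\in(0,1]$ and an
\emph{address}, which is a sequence of uniform symbols from $[B]$. All choices
are independent. A \emph{level-$j$ cell} is a string in $[B]^j$, identified with
the set of coordinates whose address begins with it. The single level-$0$ cell
is $[d]$, and it is the only cell used for nearest neighbor search.

Let $G$ be diagonal with entries $(\mu/U_i)^{1/p}$. For $s>0$,
\begin{equation}\label{eq:tail}
  \Pr[|Gy(i)|\ge s]=\min\{1,\mu|y(i)|^p/s^p\}.
\end{equation}
For a level-$j$ cell $I$, the \emph{record} $\rec_t(y,I)$ is $\pow_{\theta_{t,j}}$
applied to the entry of $Gy$ of largest magnitude in $I$. Ties are broken by
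index, and an empty cell has record $0$. Write
$\hat y_t(I)=\rt_{\theta_{t,j}}(\rec_t(y,I))$. By \eqref{eq:tail} and a union bound,
for every integer $h\ge1$,
\begin{equation}\label{eq:rec}
  \Pr[|\rec_t(y,I)|\ge h]\le\alpha_t(5^p/B)^j\|y\|^p/h .
\end{equation}

One analysis will cover both applications.

\begin{setting}\label{set}
We fix a vector $z$ with $\|z\|\le1$ and sets $\cS_0,\dots,\cS_J$. Each $\cS_j$
contains at most four vectors, each of norm at most $3^{j+1}$. Let
$W=\|Gz\|_\infty$. Coordinate $i$ is \emph{$(t,j)$-active} if
$|Gy(i)|\ge\theta_{t,j}$ for some $y\in\cS_j$. The \emph{collision} event $\cC_t$
occurs if, for some $j\le J$, a level-$j$ cell contains two $(t,j)$-active
coordinates. Real-valued functions $W_0,\dots,W_T$ of the block are \emph{valid
reports} if $|W_t-W|\le2^{-t}/10$ whenever $\cC_t$ does not occur.
\end{setting}

Outside $\cC_t$, equation \eqref{eq:round} gives the following for every
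$y\in\cS_j$ and every level-$j$ cell $I$:
\begin{equation}\label{eq:clean}
\begin{cases}
  |\hat y_t(I)-Gy(i)|\le\theta_{t,j}&\text{if $I$ contains a $(t,j)$-active coordinate $i$,}\\
  \hat y_t(I)=0&\text{if it contains none.}
\end{cases}
\end{equation}
Indeed, in the first case either $Gy(i)$ is the largest entry in $I$, or all
entries of $Gy$ in $I$ have magnitude below $\theta_{t,j}$.

\begin{lemma}\label{lem:coll}
In Setting~\ref{set}, we have $\Pr[W>1]\le\mu$, $\Pr[\cC_t]\le C\alpha_t^2$, and
$\Pr[\cC_t,\,W>1]\le C\mu\alpha_t$.
\end{lemma}
\begin{proof}
By \eqref{eq:tail}, $\sum_i\Pr[|Gz(i)|>1]\le\mu$, which gives the first bound. Also
by \eqref{eq:tail}, the expected number of $(t,j)$-active coordinates is at most
$A_j=4\cdot3^p\,15^{jp}\alpha_t$. Two coordinates share a level-$j$ cell with
probability $B^{-j}$, so $\Pr[\cC_t]\le\sum_jB^{-j}A_j^2\le C\alpha_t^2$.

Now condition on $U_i$ and the address of $i$. A collision needs either two other
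active coordinates in one cell, or another active coordinate in a cell containing
$i$. Its conditional probability is thus at most
$\sum_jB^{-j}(A_j^2+A_j)\le C\alpha_t$. Multiply by $\Pr[|Gz(i)|>1]$ and sum over $i$.
\end{proof}

\subsection{Combining the Precisions}

Let $\sigma=(p+2)/2$, so that $2<\sigma<p$. Define the nonincreasing sequence
$M_t=\lceil2^{\sigma(T-t)}/\mu\rceil$. Substituting $s=T-t$ shows that
\begin{equation}\label{eq:cost}
  \sum_{t=0}^TM_t\phi(\alpha_t)\le\frac C\mu\sum_{s\ge0}(1+s)2^{(\sigma-p)s}\le C2^{pT},
  \qquad \sum_{t=0}^TM_t\le C2^{2pT}.
\end{equation}

\begin{lemma}\label{lem:est}
For $\gamma,\delta\in(0,\frac12]$ there are $T$ with $2^T=O(1/\gamma)$, an integer
$\lambda=O(\log(1/\delta))$, and an estimator with the following property. Draw
$\lambda$ groups of $M_0$ independent blocks. In any instance of
Setting~\ref{set}, given the valid report $W_t$ from the first $M_t$ blocks of
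each group for each $t$, the estimator returns $\|z\|^p\pm\gamma$ with probability
at least $1-\delta$.
\end{lemma}
\begin{proof}
Within a block, set $Z_0=W_0$, and let $Z_t$ be the point of
$[Z_{t-1}-2^{-t},Z_{t-1}+2^{-t}]$ closest to $W_t$. Thus $|Z_{t'}-Z_t|\le2^{-t}$ for
$t'\ge t$. Put
\[
  \psi(s)=\min\{1,\max\{0,s-3\}\},\qquad D_0=\psi(Z_0),\qquad
  D_t=\psi(Z_t)-\psi(Z_{t-1}).
\]
With $c_p=\int_3^4s^{-p}\,ds$, one group produces
\[
  F=\frac1{c_p\mu}\sum_{t=0}^T\frac1{M_t}\sum_{b=1}^{M_t}D_t^{(b)},
\]
where the superscript indexes blocks. The required reports are available because
$M_t$ is nonincreasing. By telescoping, $\E F=\E\psi(Z_T)/(c_p\mu)$.

\emph{Bias.} By \eqref{eq:tail}, $\E\sum_i\psi(|Gz(i)|)=c_p\mu\|z\|^p$. This sum
differs from $\psi(W)$ by at most the number of pairs of coordinates that both
exceed $3$ in magnitude. Hence
\[
  |\E\psi(W)-c_p\mu\|z\|^p|\le\mu^2 .
\]
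We compare $\psi(Z_T)$ with $\psi(W)$ in three cases.
\begin{itemize}
\item If $\cC_0$ occurs, they differ by at most $1$. Since $\alpha_0=60^p\mu$, this
has probability at most $C\mu^2$.
\item If $\cC_0$ does not occur and $W\le1$, then $Z_T\le Z_0+1\le2.1$, and both
vanish.
\item Otherwise, let $\tau\ge1$ be the first $t$ for which $\cC_t$ occurs, with
$\tau=T+1$ if there is none. For $1\le t<\tau$, validity gives
$|W_t-W_{t-1}|\le2^{-t}$, so $Z_t=W_t$ for all $t<\tau$. Therefore
$|Z_T-W|\le2^{1-\tau}+2^{1-\tau}/10\le3\cdot2^{-\tau}$.
\end{itemize}
Since $\psi$ is $1$-Lipschitz, Lemma~\ref{lem:coll} yields
\[
  \E|\psi(Z_T)-\psi(W)|\le C\mu^2+C\mu2^{-T}+C\mu\sum_{t=1}^T2^{-t}\alpha_t\le C\mu2^{-T}.
\]
As $\mu\le2^{-T}$, we conclude that $|\E F-\|z\|^p|\le C2^{-T}$.

\emph{Fluctuations.} We always have $|D_t|\le2^{-t}$, and $D_t=0$ unless $Z_0>2$.
The latter event forces $\cC_0$ or $W>1$, so it has probability at most $C\mu$.
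Thus $\E D_t^2\le C\mu4^{-t}$. By independence of the blocks and the triangle
inequality over $t$, the standard deviation of $F$ is at most
\[
  C\sum_{t=0}^T\frac{2^{-t}}{\sqrt{\mu M_t}}
  \le C2^{-T}\sum_{s\ge0}2^{(1-\sigma/2)s}\le C2^{-T}.
\]

Hence $\E|F-\|z\|^p|\le C_12^{-T}$, where $C_1$ depends only on $p$. Take the least
$T\ge1$ with $10C_12^{-T}\le\gamma$. Each group is then accurate with probability
at least $0.9$, and we return the median of the $\lambda$ groups.
\end{proof}

\subsection{Putting It All Together}

\begin{theorem}\label{thm:sketch}
For $\gamma,\delta\in(0,\frac12]$ there are a random map $\sk$ from
$\{y\in\R^d:\|y\|\le\frac12\}$ to bit strings and a deterministic decoder such
that, for all $x,y$ in this ball:
\begin{enumerate}
\item the expected length of $\sk(y)$ is $O(\gamma^{-p}\log(1/\delta))$;
\item given $\sk(x)$ and $\sk(y)$, the decoder returns $\|x-y\|^p\pm\gamma$ with
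probability at least $1-\delta$.
\end{enumerate}
Computing $\sk(y)$ takes expected time $O(d\gamma^{-2p}\log(1/\delta))$, and decoding
takes time polynomial in $1/\gamma$, $\log(1/\delta)$ and the lengths of the strings.
\end{theorem}
\begin{proof}
Draw blocks as in Lemma~\ref{lem:est}. For each $t$, list $\rec_t(y,[d])$ over the
first $M_t$ blocks of every group. Write one bit saying whether this list is
nonzero, followed by its code from Lemma~\ref{lem:list}. The length and time
bounds follow from \eqref{eq:rec} and \eqref{eq:cost}.

Use Setting~\ref{set} with $z=x-y$, $J=0$ and $\cS_0=\{x,y\}$. Let
$W_t=|\hat x_t([d])-\hat y_t([d])|$. Every inactive coordinate has
$|Gz(i)|<2\theta_{t,0}$. So outside $\cC_t$, \eqref{eq:clean} gives
$|W_t-W|\le4\theta_{t,0}\le2^{-t}/10$. The reports are valid, and
Lemma~\ref{lem:est} applies.
\end{proof}

\section{Nearest Neighbor Search for $p>2$}\label{sec:nn}

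In the \emph{near neighbor} problem with radius $r$, an algorithm must output
either a point of $P$ within $(1+\eps)r$ of $q$ or the symbol $\bot$. It
\emph{fails} if it outputs $\bot$ although some $x^*\in P$ has $\|q-x^*\|\le r$. We
scale so that $r=1$, and write $P(a,\rho)=\{x\in P:\|x-a\|\le2\rho\}$.

\subsection{Constant Factor Approximation}

This step is the method of \cite{BG}, which we include for completeness. Let
$\cM(y)(i)=\sgn(y(i))|y(i)|^{p/2}$. If $\|x\|,\|y\|\le\rho$, then
\begin{equation}\label{eq:mazur}
  \|\cM(x)-\cM(y)\|_2\le\tfrac p2(2\rho)^{p/2-1}\|x-y\|,\qquad
  \|x-y\|\le2\|\cM(x)-\cM(y)\|_2^{2/p}.
\end{equation}
The first inequality follows from the mean value theorem and H\"older's
inequality. The second holds for all $x,y$, because
$|x(i)-y(i)|^{p/2}\le2^{p/2-1}|\cM(x)(i)-\cM(y)(i)|$.

Put $R=2\cdot12^{p/2}$, $R_0=4\sqrt d$ and $R_{k+1}=12R_k^{1-2/p}$. Each step
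multiplies $\ln(R_k/12^{p/2})$ by $1-2/p$, so $R_K\le R$ for some
$K=O(\log\log d)$.

We build independent tables from Lemma~\ref{lem:euclid} with
$\delta=1/(100(K+1))$. The first is for $P$ with radius $\sqrt d$. For $a\in P$ and
$k<K$, table $(a,k)$ is for the points $\cM(x-a)$ with $x\in P(a,R_k)$, and has
radius $s_k=\frac p2(4R_k)^{p/2-1}$.

\begin{lemma}\label{lem:const}
If $\|q-x^*\|\le1$ for some $x^*\in P$, then with probability at least $0.99$
Algorithm~\ref{alg:const} returns $a\in P$ with $\|q-a\|\le R$.
\end{lemma}
\begin{proof}
We have $\|q-x^*\|_2\le\sqrt d$, so a successful first lookup gives
$\|q-a\|\le\|q-a\|_2\le R_0$. Suppose $\|q-a\|\le R_k$. Since $R_k\ge1$, we have
$x^*\in P(a,R_k)$. By \eqref{eq:mazur}, $\cM(x^*-a)$ is within $s_k$ of $\cM(q-a)$. A
successful lookup then gives $a'$ with
\[
  \|q-a'\|\le2(4s_k)^{2/p}=8(p/2)^{2/p}R_k^{1-2/p}\le R_{k+1}.
\]
Each table is independent of the earlier lookups. A union bound over the $K+1$
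lookups completes the proof.
\end{proof}

\subsection{Relative Error Approximation}

Draw $\sk$ from Theorem~\ref{thm:sketch}, independently of the tables above, with
\[
  \gamma=\frac{\eps}{2(4R)^p},\qquad\delta=\frac1{100n}.
\]
Let $\Lambda=O(\eps^{-p}\log n)$ be $100$ times the bound on its expected length.
The \emph{sketch table} of $a\in P$ has an entry for each well-formed string of at
most $\Lambda$ bits. The entry is a point $x\in P(a,R)$ that minimizes the
decoder's output on this string and $\sk((x-a)/(4R))$.

\begin{lemma}\label{lem:near}
Algorithm~\ref{alg:eps} solves the near neighbor problem with failure probability
at most $0.1$. It makes $O(\log\log d)$ lookups and runs in time
$d\eps^{-2p}\polylog(nd)$. Its tables take space and preprocessing time
$n^{O(\eps^{-p})}\poly(d)$.
\end{lemma}
\begin{proof}
Suppose $\|q-x^*\|\le1$, and condition on a point $a$ with $\|q-a\|\le R$. Then
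$x^*\in P(a,R)$, and all vectors being sketched have norm at most $\frac12$. With
probability at least $0.98$, the query's sketch has at most $\Lambda$ bits and all
of the at most $n$ estimates are accurate. After multiplication by $(4R)^p$, each
is within $\eps/2$ of $\|q-x\|^p$. The stored minimizer $x$ therefore satisfies
\[
  \|q-x\|^p\le\|q-x^*\|^p+\eps\le1+\eps ,
\]
so it passes the final test. With Lemma~\ref{lem:const}, the failure probability
is at most $0.03$.

There are $n$ sketch tables, each with at most $2^{\Lambda+1}=n^{O(\eps^{-p})}$
entries. Filling an entry takes $n$ calls to the decoder. The Euclidean tables
take total time $\poly(nd)$. Finally, we abort the preprocessing or a query if it
exceeds $100$ times its bound on expected time. This adds at most $0.02$ to the
failure probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:reduce} in the appendix finds a $(1+\eps)^2$-approximate nearest
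neighbor using $O(\log(n/\eps))$ near neighbor queries, with radii from a fixed set
of size $\poly(n/\eps)$. For each radius, build $O(\log\log(n/\eps))$ independent
copies of the structure in Lemma~\ref{lem:near}, and accept any answer other than
$\bot$. With probability at least $0.9$ none of the queries fails. Replace $\eps$
by $\eps/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trade}]
Split $P$ into groups of size at most $g=\lfloor n^{c\beta\eps^p}\rfloor$, using
$\lceil n/g\rceil$ groups. For a small enough $c>0$, Theorem~\ref{thm:main} needs
space and time $n^\beta\poly(d)$ per group. Groups of fewer than four points are
simply scanned. Query every group and return the best answer. Only the group
containing the nearest neighbor has to succeed.
\end{proof}

\section{Metric Compression for $p>2$}\label{sec:comp}

We now prove the upper bound in Theorem~\ref{thm:comp}. Let the points be $x_u$
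for $u\in[n]$.

\subsection{Links and Routes}

Set $V_0=[n]$, and form $V_{j+1}$ by keeping each element of $V_j$ independently
with probability $1/(2B)$. For $u\in V_j\setminus V_{j+1}$, order the other elements
of $V_j$ by distance from $u$. Create a \emph{level-$j$ link} from $u$ to each of
them, up to and including the first one in $V_{j+1}$. That element is the
\emph{parent} of $u$ at level $j$. If $V_{j+1}$ is empty, link $u$ to all of them.
An element of $V_{j+1}$ is its own parent at level $j$. A link $(u,v)$ carries the
vector $x_u-x_v$.

Let $F_j$ be the set of level-$j$ links. Given $V_j$, each element creates at most
$2B$ links in expectation, so $\E|F_j|\le2Bn(2B)^{-j}$. We may therefore fix an
outcome in which $V_j$ is eventually empty and
\begin{equation}\label{eq:links}
  \sum_jB^j|F_j|\le4Bn .
\end{equation}
In particular there are $O(n)$ links, all at levels $O(\log n)$.

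For $u\ne v$, let $u_0=u$ and $v_0=v$, and let $u_{j+1},v_{j+1}$ be the level-$j$
parents of $u_j,v_j$. The \emph{route} stops at the first $J$ for which $u_J=v_J$
or a level-$J$ link joins them. This happens at the last nonempty level at the
latest. The route uses a link at level $J$ or $J-1$, so $J=O(\log n)$. Put
\[
  z_j=x_{u_j}-x_{v_j},\qquad a_j=x_{u_j}-x_{u_{j+1}},\qquad b_j=x_{v_j}-x_{v_{j+1}},
\]
so that $z_j=z_{j+1}+a_j-b_j$. For $j<J$ neither of $u_j,v_j$ links to the other.
Hence $\|a_j\|,\|b_j\|\le\|z_j\|$, and $\|z_{j+1}\|\le3\|z_j\|$. By induction,
\begin{equation}\label{eq:route}
  \|z_j\|\le3^j\|z_0\|\quad(j\le J),\qquad
  \|a_j\|,\|b_j\|\le3^j\|z_0\|\quad(j<J).
\end{equation}
Each of $a_j$, $b_j$ and $z_J$ is zero or, up to sign, the vector of a link at the
corresponding level. Negating a vector negates its records.

\subsection{Decoding Along a Route}

\begin{lemma}\label{lem:chain}
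Suppose $\|z_0\|\le1$. Use Setting~\ref{set} with $z=z_0$, $\cS_J=\{z_J\}$, and
$\cS_j=\{z_j,z_{j+1},a_j,b_j\}$ for $j<J$. A valid report $W_t$ can be computed from
the precision-$t$ records of $z_J$ in the level-$J$ cells and of $a_j,b_j$ in the
level-$j$ cells.
\end{lemma}
\begin{proof}
The norm conditions hold by \eqref{eq:route}. Fix $t$ and drop it from the
notation, writing $\theta_j=\theta_{t,j}$. For level-$J$ cells set
$\hat Y_J(I)=\hat z_J(I)$. For $j<J$ and a level-$j$ cell $I$, set
\[
  \hat Y_j(I)=\hat a_j(I)-\hat b_j(I)+
  \sum_{I'}\hat Y_{j+1}(I')\,\mathbf 1\bigl[|\hat Y_{j+1}(I')|>2\theta_j\bigr],
\]
where $I'$ runs over the $B$ level-$(j+1)$ cells extending $I$. Report
$W_t=|\hat Y_0([d])|$.

Assume there is no collision. Let $Y_j(I)=Gz_j(i)$ if $I$ contains a $j$-active
coordinate $i$, and $Y_j(I)=0$ otherwise. We show by downward induction that
\[
  |\hat Y_j(I)-Y_j(I)|\le5\theta_j .
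\]
For $j=J$ this follows from \eqref{eq:clean}. Let $j<J$. By induction, each
$\hat Y_{j+1}(I')$ is within $5\theta_{j+1}=\theta_j$ of $Y_{j+1}(I')$. There are three
kinds of cells $I'$.
\begin{itemize}
\item Suppose $I'$ contains no $j$-active coordinate. Since $z_{j+1}\in\cS_j$, we
have $|Y_{j+1}(I')|<\theta_j$. The term for $I'$ is discarded.
\item Suppose $I'$ contains a $j$-active coordinate $i$ that is also
$(j+1)$-active. Then $Y_{j+1}(I')=Gz_{j+1}(i)$. Whether or not it is discarded, the
term is within $3\theta_j$ of this value.
\item Suppose $I'$ contains a $j$-active coordinate $i$ that is not $(j+1)$-active.
Then $|Gz_{j+1}(i)|<\theta_{j+1}$. No other coordinate of $I'$ is $j$-active, so
$|Y_{j+1}(I')|<\theta_j$. The term is discarded, and so it is within $\theta_j$ of
$Gz_{j+1}(i)$.
\end{itemize}
If $I$ has no $j$-active coordinate, then $\hat Y_j(I)=0=Y_j(I)$ by \eqref{eq:clean}.
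Otherwise it has exactly one, say $i$. The sum over $I'$ is then within
$3\theta_j$ of $Gz_{j+1}(i)$. By \eqref{eq:clean}, $\hat a_j(I)$ and $\hat b_j(I)$ are
within $\theta_j$ of $Ga_j(i)$ and $Gb_j(i)$. Since $z_j=z_{j+1}+a_j-b_j$, the
induction is complete.

Finally, $|Y_0([d])|$ is within $\theta_0$ of $W$, because inactive coordinates have
$|Gz_0(i)|<\theta_0$. Thus $|W_t-W|\le6\theta_0=2^{-t}/10$.
\end{proof}

\subsection{Putting It All Together}

\paragraph{The encoding.}
For each link $f$, with vector $y_f$, store its level, its endpoints, whether it
leads to a parent, and $\ell_f=\lceil\log_2\|y_f\|\rceil$. By \eqref{eq:links} this
takes $O(n\log n+n\log\log\Phi)$ bits, and it determines all routes.

Draw blocks as in Lemma~\ref{lem:est}, with $\gamma=4^{-p}\eps$ and $\delta=c/n^3$
for a small constant $c$. For a level-$j$ link $f$, let $L_f$ be the least integer
power of two with $2^{\ell_f}\le2\cdot3^jL_f$. For each $t\le T$ and each $s\ge0$,
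form the list of the $\lambda M_tB^j$ records
\[
  \rec_t\bigl(y_f/(2^sL_f),\,I\bigr),
\]
over all level-$j$ cells $I$ and the first $M_t$ blocks of each group. For each
nonzero list, write $s$ in unary and then the code from Lemma~\ref{lem:list}. Use
$O(1)$ further bits to mark the end of the data for $(f,t)$. The blocks themselves
are not stored.

\paragraph{Its length.}
We have $\|y_f\|/(2^sL_f)\le2\cdot3^j2^{-s}$ and $B\ge15^p$. By \eqref{eq:rec},
Lemma~\ref{lem:list} applies with $\alpha=2^p2^{-ps}\alpha_t$. For this $\alpha$ we
have $\phi(\alpha)\le C(1+s)2^{-ps}\phi(\alpha_t)$, and the list is nonzero with
probability at most $\lambda M_tB^j\alpha$. Its expected cost, including the unary
label, is therefore at most
\[
  C\lambda M_tB^j(1+s)2^{-ps}\phi(\alpha_t).
\]
Sum over $s$, then over $t$ using \eqref{eq:cost}, and then over links using
\eqref{eq:links}. The expected total, including the $O(nT)$ end markers, is
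$O(\lambda2^{pT}n)=O(\eps^{-p}n\log n)$.

\paragraph{The decoder.}
Fix $u\ne v$, and let $\rho=\|x_u-x_v\|$. Let $L\ge\rho$ be a power of two. By
\eqref{eq:route}, each level-$j$ link on the route has $2^{\ell_f}\le2\cdot3^jL$. So
$L\ge L_f$, and the records of $y_f/L$ are available. Applying
Lemmas~\ref{lem:chain} and~\ref{lem:est} to the points divided by $L$ gives an
estimate $H_L$. With probability at least $1-\delta$,
\begin{equation}\label{eq:HL}
  |H_L-(\rho/L)^p|\le\gamma .
\end{equation}

The decoder starts at the least power of two $L$ that is at least the sum of
$2^{\ell_f}$ along the route. By the triangle inequality and \eqref{eq:route},
$\rho\le L\le12\cdot3^J\rho$. It halves $L$ as long as $H_L<2^{-p}-\gamma$, and then
outputs $LH_L^{1/p}$.

There are $O(n^2\log n)$ triples $(u,v,L)$ with $\rho\le L\le12\cdot3^J\rho$. So
\eqref{eq:HL} holds for all of them with probability at least $\frac34$. By
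Markov's inequality, some choice of blocks achieves this with an encoding of at
most twice the expected length. Fix such a choice.

By \eqref{eq:HL}, the decoder halves $L$ only when $\rho<L/2$. Thus it maintains
$L\ge\rho$ and terminates. At termination,
$(\rho/L)^p\ge2^{-p}-2\gamma\ge\frac34\,2^{-p}$. Hence $H_L$ has relative error at most
$\frac43\,2^p\gamma\le\eps$, and so does its $p$th root. This proves the upper bound
in Theorem~\ref{thm:comp}.\qed

\section{Lower Bounds}\label{sec:lb}

Assume $n^{-1/(2p)}\le\eps\le\eps_0$, and put
\[
  m=\lfloor(25p\eps)^{-p}\rfloor,\qquad a=m^{-1/p}.
\]
Then $m=\Theta(\eps^{-p})$, $1\le m\le\sqrt n/4$ and $25p\eps\le a\le1$. We will use
$(1-a)^p\le1-a$, and $(1+\xi)^{1/p}\ge1+\xi/(2p)$ for $0\le\xi\le1$.

\subsection{Lower Bound for Compression}

Let $e_k$ and $e'_i$ be distinct standard basis vectors, for
$k\le\lceil n/2\rceil$ and $i\le\lfloor n/2\rfloor$. Given $m$-element sets
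$S_i\subseteq[\lceil n/2\rceil]$, take the points $e_k$ and
$y_i=e_i'+a\sum_{k\in S_i}e_k$. All distances lie in $[1,2]$. Moreover,
$\|y_i-e_k\|^p$ equals $3$ if $k\notin S_i$, and is at most $3-a$ if $k\in S_i$. The
corresponding distances differ by a factor of at least
\[
  1+\frac a{6p}>1+4\eps\ge\frac{1+\eps}{1-\eps}.
\]
So a compression determines every $S_i$. It needs
$\lfloor n/2\rfloor\log_2\binom{\lceil n/2\rceil}m=\Omega(\eps^{-p}n\log n)$ bits in the
worst case.

Next take the origin and the points $4^{k_i}e_i$ for $i<n$, where
$0\le k_i\le\log_4(\Phi/2)$ are integers. All distances lie in $[1,\Phi]$, and a
compression determines every $k_i$. This needs $\Omega(n\log\log\Phi)$ bits, which
completes the proof of Theorem~\ref{thm:comp}.\qed

\subsection{Lower Bound for Search}

We use P\u{a}tra\c{s}cu's bound for lopsided set disjointness in the following
form.

\begin{imported}[\cite{Pat}]
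There are absolute constants $c_0,b_0>0$ with the following property for $b\ge b_0$.
Alice holds $S\subseteq[mb]$ with $|S|=m$, and Bob holds $S'\subseteq[mb]$. In any
public-coin protocol deciding whether $S\cap S'=\emptyset$ with error at most
$10^{-4}$, Alice sends at least $c_0m\log_2b$ bits or Bob sends at least
$c_0m\sqrt b$ bits.
\end{imported}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $b=\lfloor n/m\rfloor$. Choose a prime $s=O(m^2\log n)$ with $s\ge6m^2\log_2n$, and
let $d=s^2$. For $k\in[mb]$, let $A_k\subset\mathbb F_s^2$ be the graph of a distinct
polynomial of degree at most $\log_2n$. These sets have size $s$, and any two share
at most $\log_2n$ elements.

Bob stores the points $x_k=s^{-1/p}\mathbf 1_{A_k}$ for $k\in S'$. Alice's query is
$q=as^{-1/p}\mathbf 1_A$, where $A=\bigcup_{k\in S}A_k$. Directly,
\[
  \|q-x_k\|^p=\frac{|A|}{ms}+1-\frac{|A\cap A_k|}s\bigl(1+a^p-(1-a)^p\bigr).
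\]
The last factor lies in $[a,2]$. Put $\zeta=m(\log_2n)/s\le a/6$, so that
$1-\zeta\le|A|/(ms)\le1$. If $k\in S$, the expression is at most $2-a$. If $k\notin S$,
then $|A\cap A_k|/s\le\zeta$, and the expression is at least $2-3\zeta\ge2-a/2$. The
distances in the two cases differ by a factor of at least $1+a/(8p)>1+\eps$.

With $r=(2-a)^{1/p}$, the data structure therefore decides disjointness. Suppose it
has $\Sigma$ cells. The players simulate $O(1)$ independent copies and take the
majority. Alice sends $O(Q\log\Sigma)$ bits, and Bob sends $O(Qw)=O(n^{1/3})$ bits.
Since $m\sqrt b=\Omega(\sqrt n)$, for large $n$ we must have
$Q\log\Sigma=\Omega(m\log b)=\Omega(\eps^{-p}\log n)$.
\end{proof}

These instances lie in the unit ball, where no localization is needed. A single
sketch table centered at the origin decides them with one probe and
$n^{O(\eps^{-p})}$ cells. So Theorem~\ref{thm:lb} is tight for such instances when
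$Q=O(1)$.

\begin{thebibliography}{99}
\bibitem{And} A. Andoni. \emph{Nearest Neighbor Search: the Old, the New, and the
Impossible}. PhD thesis, MIT, 2009.
\bibitem{AIP} A. Andoni, P. Indyk, M. P\u{a}tra\c{s}cu. On the optimality of the
dimensionality reduction method. FOCS 2006.
\bibitem{AKO} A. Andoni, R. Krauthgamer, K. Onak. Streaming algorithms via
precision sampling. FOCS 2011.
\bibitem{ANNRW} A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn, E. Waingarten.
Data-dependent hashing via nonlinear spectral gaps. STOC 2018.
\bibitem{BBM} Y. Bao, A. Baweja, N. Menand, E. Waingarten, N. White, T. Zhang.
Average-distortion sketching. FOCS 2025.
\bibitem{BJKS} Z. Bar-Yossef, T. S. Jayram, R. Kumar, D. Sivakumar. An information
statistics approach to data stream and communication complexity.
\emph{J. Comput. Syst. Sci.}, 2004.
\bibitem{BG} Y. Bartal, L.-A. Gottlieb. Approximate nearest neighbor search for
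$\ell_p$-spaces $(2<p<\infty)$ via embeddings. \emph{Theor. Comput. Sci.}, 2019.
\bibitem{Gil} M. Giles. Multilevel Monte Carlo path simulation.
\emph{Oper. Res.}, 2008.
\bibitem{HIM} S. Har-Peled, P. Indyk, R. Motwani. Approximate nearest neighbor:
towards removing the curse of dimensionality. \emph{Theory Comput.}, 2012.
\bibitem{IW} P. Indyk, T. Wagner. Optimal (Euclidean) metric compression.
\emph{SIAM J. Comput.}, 2022.
\bibitem{KPS} R. Krauthgamer, N. Petruschka, S. Sapir. The power of recursive
embeddings for $\ell_p$ metrics. FOCS 2025.
\bibitem{KNT} D. Kush, A. Nikolov, H. Tang. Near neighbor search via efficient
average distortion embeddings. SoCG 2021.
\bibitem{KOR} E. Kushilevitz, R. Ostrovsky, Y. Rabani. Efficient search for
approximate nearest neighbor in high dimensional spaces.
\emph{SIAM J. Comput.}, 2000.
\bibitem{MMMWZ} R. A. Meyer, C. Musco, C. Musco, D. P. Woodruff, S. Zhou.
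Near-linear sample complexity for $L_p$ polynomial regression. SODA 2023.
arXiv:2211.06790.
\bibitem{OAI} OpenAI. Subpolynomial dimension reduction in $L_p$. Preprint,
github.com/openai/math, September 2026.
\bibitem{Pat} M. P\u{a}tra\c{s}cu. Unifying the landscape of cell-probe lower
bounds. \emph{SIAM J. Comput.}, 2011.
\bibitem{TZ} M. Thorup, U. Zwick. Spanners and emulators with sublinear distance
errors. SODA 2006.
\end{thebibliography}

\appendix
\section{Deferred Proofs}

\subsection{Coding Sparse Lists}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Use a prefix-free code that spends $O(1+\ln h)$ bits on a positive integer $h$.
Write the number $\nu$ of nonzero entries, the gaps between their positions, and
their signs and magnitudes. The gaps sum to at most $M$, so by concavity the
length is
\[
  O\Bigl(\nu\ln(eM/\nu)+\sum_{k:\,N_k\ne0}\ln|N_k|\Bigr).
\]
The first term is concave and increasing for $\nu\in[0,M]$, and
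$\E\nu\le M\min\{1,\alpha\}$. Its expectation is thus $O(M\phi(\alpha))$. Each entry
contributes at most $\sum_{h\ge2}\frac\alpha h\ln\frac h{h-1}\le\alpha$ to the
expectation of the second term.
\end{proof}

\subsection{Euclidean Tables}

\begin{proof}[Proof of Lemma~\ref{lem:euclid}]
For a standard Gaussian vector $g$ and a uniform $\omega\in[0,1]$, map $y$ to the bit
$\lfloor\langle g,y\rangle/(4s)+\omega\rfloor\bmod2$. Let $\kappa=\|x-y\|_2/(4s)$. The
bits of $x$ and $y$ differ with probability
$\E\,\mathrm{dist}(\kappa\xi,2\mathbb Z)$, where $\xi$ is standard normal.

If $\kappa\le\frac14$, this is at most $\E|\kappa\xi|\le0.2$. If $\kappa\ge1$, it is at
least
\[
  \frac{\E[1-\cos(\pi\kappa\xi)]}\pi=\frac{1-e^{-\pi^2\kappa^2/2}}\pi\ge0.3 .
\]
Concatenate $O(\log(n/\delta))$ independent bits. For each possible string, store a
point whose string differs from it in at most a quarter of the positions, or
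$\bot$ if there is none. Hoeffding's inequality and a union bound over the points
prove the claim.
\end{proof}

\subsection{From Near to Nearest Neighbors}

The following is a simple polynomial-space version of the reduction in \cite{HIM}.

\begin{lemma}\label{lem:reduce}
Let $\mathcal R$ consist of the integer powers of $1+\eps$ that lie in
$[\Delta/8,\,8\Delta/\eps]$ for some nonzero distance $\Delta$ between points of $P$.
Then $|\mathcal R|=\poly(n/\eps)$, and $O(\log|\mathcal R|)$ near neighbor queries
with radii in $\mathcal R$ find a $(1+\eps)^2$-approximate nearest neighbor,
provided none of them fails.
\end{lemma}
\begin{proof}
The size bound is immediate. Let $x^*$ be a nearest neighbor, at distance $r^*$.
Binary search finds consecutive $r^-<r^+$ in $\mathcal R\cup\{0,\infty\}$ such that the
query at $r^-$ gave $\bot$ (or $r^-=0$) and the query at $r^+$ gave a point $x$ (or
$r^+=\infty$). In particular $r^*\ge r^-$. For every nonzero distance $\Delta$, the
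set $\mathcal R$ contains an element of $[\Delta/\eps,\,8\Delta/\eps]$.

If $r^+=\infty$, then $r^*\ge\mathrm{diam}(P)/\eps$, and any point will do. Otherwise
we return $x$. If $r^+=(1+\eps)r^-$, then $\|q-x\|\le(1+\eps)^2r^*$.

In the remaining case $r'=r^+/(1+\eps)$ is not in $\mathcal R$. Suppose
$\Delta=\|x-x^*\|>0$. Then $\Delta\le2(1+\eps)r^+\le8r'$, so $r'\notin\mathcal R$ forces
$r'>8\Delta/\eps$. Hence $r^*\ge r^-\ge\Delta/\eps$, and
$\|q-x\|\le r^*+\Delta\le(1+\eps)r^*$.
\end{proof}

\end{document}
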